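\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{thm}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}
\newcommand{\sX}{\mathcal X}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\fE}{\mathsf E}
\newcommand{\fF}{\mathsf F}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
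\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\pD}{{}^pD^{\le0}}

\begin{document}
\title[Unipotent Blocks of Types $B$, $C$ and $D$]
{Derived Equivalences for Unipotent Blocks of Types $B$, $C$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be an odd prime not dividing $q(q-1)$. We prove that two unipotent
$\ell$-blocks of the groups $O^\pm_{2n}(q)$, of any ranks and signs, are derived
equivalent if and only if they have the same weight. The same holds for the groups
$Sp_{2n}(q)$, and for the groups $SO_{2n+1}(q)$. The defect groups are arbitrary, and
$\ell$ may be a unitary prime. In particular, each of these blocks is derived
equivalent to a principal block. The equivalences which Harish-Chandra induction
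does not supply are constructed by Deligne--Lusztig induction from a Levi subgroup
with a unitary factor.
\end{abstract}

\maketitle

Du and Scott \cite{DS1}, \cite{DS2} introduced their $q$-Schur algebras of types $B$
and $D$ in order to carry the Dipper--James theory \cite{DJ} of $GL_n(q)$ over to the
symplectic and orthogonal groups in non-defining characteristic $\ell$. For linear
primes, the decomposition numbers do reduce to type $A$; see \cite{GrH} and
\cite[\S3]{DS2}. The other odd primes, called unitary, are much less well understood.
In type $A$, Chuang and Rouquier \cite{CR} later proved a structure theorem for the
blocks themselves: the derived category of a unipotent block of $GL_n(q)$ depends only
on its weight, and not on $n$. We prove the corresponding theorem in types $B$, $C$ and
$D$, for linear and unitary primes alike.

\begin{main}
Let $q$ be a prime power and $\ell$ an odd prime not dividing $q(q-1)$. Fix one of the
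three families $SO_{2n+1}(q)$, $Sp_{2n}(q)$, $O^\pm_{2n}(q)$, where $n$ and the sign
vary. Two unipotent blocks over $\overline{\mathbb F}_\ell$ of groups in this family
are derived equivalent if and only if they have the same weight.
\end{main}

For weight $w<\ell$ the defect groups are abelian, and the statement is one that
Brou\'e's abelian defect group conjecture predicts. For $w\ge\ell$ they are not abelian
and that conjecture does not apply. Our proof makes no distinction between the two cases.

The closest earlier result is due to Dudas, Varagnolo and Vasserot \cite{DVV}. In types
$B$ and $C$, they obtain from Harish-Chandra induction derived equivalences between the
blocks in an orbit of an affine Weyl group; see also \cite{LSZ} for categorical actions
on finite classical groups. These extend the Morita equivalences of Hiss and Kessar
\cite{HK}, which go back to Scopes \cite{S}. However, the blocks of a given weight fall
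into infinitely many orbits at a linear prime, and into about $e/2$ orbits at a unitary
prime, $e$ being the order of $q^2$ modulo $\ell$. We pass from one orbit to another by
Deligne--Lusztig induction along a parabolic subgroup opposite to its Frobenius image.
This functor is not exact, but it becomes exact for another $t$-structure, and there
Scopes' argument applies. The $t$-structure is constructed from Eteve's
Deligne--Lusztig category $\mathcal O$ \cite{E1}. In a different direction, Eteve
\cite{E2} has recently compared the unipotent blocks of a fixed root datum for different
values of $q$.

The plan is as follows. Section 1 contains the combinatorics of symbols and cores.
Section 2 gives the equivalences coming from Harish-Chandra induction, in a form which
includes type $D$. In Section 3 we construct a tilting complex for an arbitrary finite
reductive group, and in Section 4 we prove its compatibility with Deligne--Lusztig
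induction. The main results are in Section 5. Section 6 describes what is left open.

\section{Symbols and blocks of classical types}

\noindent{\bf Notation.}
Let $k=\overline{\mathbb F}_\ell$. Let $\sO$ be a complete discrete valuation ring with
residue field $k$, whose fraction field $K$ has characteristic $0$ and is large enough
for the groups in any given argument. Write $\dec$ for the decomposition map. Let $d$
and $e$ be the orders of $q$ and $q^2$ in $k^\times$. Then $d>1$, and either $d=e$ is odd
($\ell$ is {\it linear}) or $d=2e$ ($\ell$ is {\it unitary}). We fix one of the types
$$B:\ SO_{2n+1}(q)\ (q\text{ odd}),\qquad C:\ Sp_{2n}(q),\qquad D:\ O^\pm_{2n}(q).$$
(For even $q$, the groups of types $B$ and $C$ are isomorphic.) Put $c=1$ in types $B$,
$C$, and $c=0$ in type $D$. For one of these groups $G$, let $G^\circ$ be the group of
rational points of the identity component. In type $D$ with $n>0$ it has index $2$, and
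$\sgn$ denotes the non-trivial character of $G/G^\circ$. An irreducible character of
$G$ is {\it unipotent} if it lies over a unipotent character of $G^\circ$, and a block
is unipotent if it contains such a character.

Let $\La_0=\{(a,j)\in\BZ\times\BZ/2\mid a<0\}$. A {\it symbol} is a subset
$\La\subseteq\BZ\times\BZ/2$ which differs from $\La_0$ in finitely many places and
satisfies $|\La\setminus\La_0|-|\La_0\setminus\La|=c$. Its elements are {\it beads}, the
other positions are {\it gaps}, and $j$ is the {\it row}. The {\it rank} of $\La$ is
$\sum_{\La\setminus\La_0}a-\sum_{\La_0\setminus\La}a$. Its {\it defect} is the number of
beads with $a\ge-m$ in row $0$ minus the number in row $1$, for $m\gg0$. The transpose
$\La^t$ is obtained by exchanging the rows, and $\La$ is {\it degenerate} if $\La=\La^t$.

Put $\xi(a,j)=(-1)^jq^a$, and let $I=\langle q,-1\rangle\subseteq k^\times$, a group of
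order $2e$. For $\ga\in I$, the {\it runner} $\ga$ consists of the positions whose
$\xi$-value reduces to $\ga$. Along a runner, $a$ varies in steps of $e$. Sliding all
beads down their runners gives the {\it core} of $\La$, and the number of one-place
slides is the {\it weight}. A {\it move of length $m\ge1$} takes a bead at $(a,j)$ to a
gap at $(a+m,j+m)$.

We use the following known facts; a general reference is \cite[Ch.~4]{GM}.

\smallskip
(F1) {\it Characters} \cite{L}. The unipotent characters of $G^\circ$ are labelled by the
pairs $\{\La,\La^t\}$ of rank $n$. In type $D$, the sign is $+$ if and only if the defect
is divisible by $4$, and a degenerate symbol of positive rank labels two characters,
which $G$ interchanges. Hence the unipotent characters of $G$ may be written $\chi_\La$,
where $\chi_{\La^t}=\chi_\La$ in types $B$, $C$, and $\chi_{\La^t}=\chi_\La\otimes\sgn$
in type $D$. For fixed $G$ and $m\gg0$, the degree $\chi_\La(1)$ is proportional to
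$$\prod_{\{z,z'\}}|\xi(z)-\xi(z')|\Big/\prod_{(a,j)}\prod_{i=1}^{a+m}(q^{2i}-1),$$
the products being over the pairs of beads, and the beads, with $a\ge-m$.

(F2) {\it Blocks} \cite{FS1}, \cite{CE}. Two unipotent characters of $G^\circ$ of positive
weight lie in the same block if and only if their cores agree up to transposition. One
of weight $0$ is the only unipotent character in its block.

(F3) {\it Basic sets} \cite{G}. The reductions of the unipotent characters in a unipotent
block of $G^\circ$ form a $\BZ$-basis of its Grothendieck group.

(F4) {\it Asai's formula} \cite{A}, \cite[\S4.6]{GM}. Let $T$ be a cyclic torus of order
$q^m-(-1)^m$, and regard $G^\circ\times T$ as a Levi subgroup of a connected group of
rank $n+m$ of the same type. The Lusztig induction of $\chi_\La\otimes1$ is
$\sum\pm\chi_{\La'}$, where $\La'$ runs over the symbols obtained from $\La$ by one move
of length $m$, provided that none of these symbols is degenerate.

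\smallskip
Two blocks of $G$ covering the same block of $G^\circ$ are equal or differ by $\sgn$. So,
by (F2), the block algebra containing $\chi_\La$ depends up to isomorphism only on the
core $\ka$ and the weight $w$ of $\La$. We denote it by $B(\ka,w)$, and note that
$B(\ka^t,w)\cong B(\ka,w)$.

\begin{lem}\label{span}
The reductions of the unipotent characters in a unipotent block of $G$ span its
Grothendieck group over $\BQ$.
\end{lem}

\begin{proof}
By (F3), we need only consider type $D$, and only the part of the Grothendieck group on
which $\otimes\sgn$ acts as $-1$. This part has a basis of elements
$\tilde\varphi-\tilde\varphi\otimes\sgn$, where $\tilde\varphi$ extends a $G$-stable
irreducible Brauer character $\varphi$ of $G^\circ$. The matrix expressing the elements
$\dec(\chi_\La-\chi_{\La^t})$ in this basis is congruent modulo $2$ to the submatrix of the
unipotent decomposition matrix of $G^\circ$ formed by the $G$-stable rows and columns.
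By (F3), the full matrix defines an isomorphism of permutation modules for $G/G^\circ$.
Passing to fixed points modulo norms, we see that the submatrix is invertible modulo $2$.
\end{proof}

For a symbol $\La$, define
\begin{gather*}
A(\La)=\{\xi(a,j)\mid(a,j)\in\La,\ (a+1,j)\notin\La\},\\
A'(\La)=\{\xi(a,j)\mid(a,j)\notin\La,\ (a+1,j)\in\La\},\\
\rho_\La(u)=\prod_{y\in A'(\La)}(u-y)\Big/\prod_{x\in A(\La)}(u-x).
\end{gather*}
Then $\rho_\La$ has degree $-2$, and $\rho_\La(0)=-q^{2-c}$. Let $h_\ga(\La)$ be the order
of the pole at $\ga\in I$ of the reduction of $\rho_\La$. Adding a bead at $z$
multiplies $\rho_\La$ by $(u-\xi(z)/q)/(u-\xi(z))$. So adding a bead on runner $\ga$
raises $h_\ga$ by one and lowers $h_{\ga/q}$ by one. In particular, $h_\ga(\La)$ depends
only on the core. Put
$$D(\La)=h_q(\La)-h_{-q}(\La),\quad\text{so that}\quad D(\La^t)=-D(\La).$$

For $\ga\in I$, let $s_\ga$ be the permutation which exchanges $(a,j)$ and $(a+1,j)$ for
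every $(a,j)$ on runner $\ga$. If $e\ge2$, let $\sigma$ be the permutation which exchanges
$(a,j)$ and $(a+1,j+1)$ for every $(a,j)$ on runner $1$. Each of these permutations
exchanges two runners, preserving their orders. Hence it acts on symbols, preserves
weights and commutes with taking cores.

\begin{defn}
Assume $e\ge2$. A core $\ka$ is {\it $w$-admissible} if $\sigma\ka$ is obtained from $\ka$
by transferring $r$ beads from runner $1$ to runner $-q$, where $r\ge\max(2w,1)$ and
$|D(\ka)|>2r$.
\end{defn}

\begin{lem}\label{conn}
Fix $w\ge0$. The equivalence relation on cores generated by $\ka\sim\ka^t$, by
$\ka\sim s_\ga\ka$ for $\ga\in I$, and by $\ka\sim\sigma\ka$ for $w$-admissible $\ka$, has
only one class.
\end{lem}

\begin{proof}
Suppose first that $\ell$ is unitary. For $0\le i<2e$, write the lowest gap of $\ka$ on
runner $q^i$ as $(i+em_i,\,m_i\bmod2)$. Cores then correspond to integer vectors $(m_i)$
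with sum $c-e$. For $i<2e-1$, the permutation $s_{q^i}$ exchanges $m_i$ and $m_{i+1}$,
while $s_{q^{-1}}$ replaces $(m_{2e-1},m_0)$ by $(m_0-2,m_{2e-1}+2)$. These generate all
permutations of the entries and all translations by even vectors of sum zero. So their
orbits are classified by the number $\nu$ of odd entries, and $\nu\equiv c-e\pmod2$.
Transposition replaces $\nu$ by $2e-\nu$, which settles the case $e=1$.

Let $e\ge2$ and $\nu\le2e-2$. We have $-q=q^{e+1}$ in $k$, and $\sigma$ replaces
$(m_0,m_{e+1})$ by $(m_{e+1}+1,m_0-1)$, transferring $r=m_0-m_{e+1}-1$ beads. Within the
given orbit, we may choose $m_0$ and $m_{e+1}$ even with $r\ge\max(2w,1)$. Now add $2N$ to
$m_1$ and subtract it from $m_2$. This keeps the orbit and $r$, and adds $4N$ to $D(\ka)$.
For large $N$ the core is $w$-admissible, and $\sigma$ raises $\nu$ by $2$. Hence all the
orbits are equivalent.

Suppose now that $\ell$ is linear, so that $e\ge3$. For $0\le i<e$, write the lowest gap on
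runner $(-1)^jq^i$ as $(i+em_{ij},j)$. The $s_\ga$ generate an affine symmetric group on
each row, and their orbits are classified by $\sum_im_{i0}$. The permutation $\sigma$
exchanges $m_{00}$ and $m_{11}$. It transfers $r=m_{00}-m_{11}$ beads and lowers
$\sum_im_{i0}$ by $r$. Within an orbit, we may give $r$ any value $\ge\max(2w,1)$, and then
make the core $w$-admissible by adding $N\gg0$ to $m_{10}$ and subtracting it from $m_{20}$.
So any two orbits are equivalent to a common third one.
\end{proof}

\begin{lem}\label{moves}
Let $\ka$ be $w$-admissible, with $r$ as in the definition, and let $\La$ have core $\ka$
and weight $w$. Let $\La'$ be obtained from $\La$ by a sequence of moves of total length at
most $r$.

$(a)$ The number $D(\La')$ is non-zero and has the same sign as $D(\ka)$.

$(b)$ Suppose that the total length is $r$ and that $\La'$ has core $\sigma\ka$ or
$(\sigma\ka)^t$. Then all the moves have length one, and $\La'=\sigma\La$. There are exactly
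$r!$ such sequences.
\end{lem}

\begin{proof}
The runners $\pm q$, $\pm q^2$ are distinct, so a move changes $D$ by at most $2$. This
proves (a). The same estimate applies to $\sigma\ka$, so in (b) the core of $\La'$ is
$\sigma\ka$.

Put $g=-q\in I$. Regard a move of length $m$ starting on runner $\ga$ as $m$ steps, leaving
the runners $\ga,g\ga,\dots,g^{m-1}\ga$. Let $n_\ga$ be the total number of steps leaving
runner $\ga$. The number of beads on runner $\ga$ changes by $n_{\ga/g}-n_\ga$. It follows
that the function $\ga\mapsto n_\ga-r\delta_{\ga,1}$ is constant on the cosets of
$\langle g\rangle$. It has sum zero, and it is non-negative, since $g\ne1$ and so each coset
contains an element $\ga\neq1$. Therefore all steps leave runner $1$, and all moves have
length one.

Number the pairs of positions exchanged by $\sigma$ consecutively, so that $\ka$ has its
beads on runner $-q$ in the places $\le0$, and its beads on runner $1$ in the places $\le r$.
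Then $\La$ has no bead on runner $-q$ beyond place $w$, and no gap on runner $1$ before
place $r+1-w>w$. Hence exactly $r$ beads of $\La$ can make a move of length one from runner
$1$. They can do so in any order, and the result is $\sigma\La$.
\end{proof}

\section{Harish-Chandra induction}

The equivalences of this section are those of \cite{DVV} in types $B$ and $C$. We give an
argument which also covers type $D$ and even $q$. The function $\rho_\La$ will play the
role of the bubble series in \cite{BSW}.

Fix a Witt tower $V_{n+1}=V_n\perp\langle v,v'\rangle$, where $v,v'$ is a hyperbolic pair,
and let $G_n$ be the corresponding groups. The stabilizer of $\langle v\rangle$ in $G_{n+1}$
is $P=(G_n\times GL_1(q))\ltimes U$, with $|U|=q^{2n+c}$. Since $\ell\nmid q(q-1)$, the
averaging idempotent $\ep$ of $GL_1(q)\ltimes U$ lies in $\sO G_{n+1}$. The bimodules
$\sO G_{n+1}\ep$ and $\ep\sO G_{n+1}$ define exact biadjoint functors $\fF$ and $\fE$, which
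preserve the sum of the unipotent blocks.

Choose $t\in G_{n+1}$ exchanging $\langle v\rangle$ and $\langle v'\rangle$ and acting on
$V_n$ as $\pm1$. Let $X\in\End(\fF)$ be right multiplication by $q^{n+c-1}\ep t\ep$. Its mate
under either adjunction is left multiplication by the same element. Let $s\in G_{n+2}$
exchange the last two hyperbolic pairs, let $\ep'$ be the product of the two idempotents
defining $\fF^2$, and let $T\in\End(\fF^2)$ be right multiplication by $q\ep's\ep'$. As in
\cite{DVV}, the Bruhat decomposition gives the braid relation for $T$, and
$$(T-q)(T+1)=0,\qquad TX_1T=qX_2,$$
where $X_i$ denotes $X$ on the $i$th functor applied.

\begin{lem}\label{eig}
Every unipotent character has a label $\La$ for which the following hold. In type $D$, every
symbol is such a label.

$(a)$ $\fF\chi_\La=\sum_{x\in A(\La)}\chi_{\La_x}$, where $\La_x$ is obtained by raising the
bead of value $x$ one place in its row, and $X$ acts on $\chi_{\La_x}$ as $x$.

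$(b)$ The numbers $h_\ga(\La)$ depend only on the block containing $\chi_\La$.
\end{lem}

\begin{proof}
Let $\theta$ be a cuspidal unipotent character of some $G_m$, whose symbol has defect $f$.
By Howlett--Lehrer theory and \cite{L}, the operators $X_1$ and $T$ generate
$\End(\fF^r\theta)$, which is a Hecke algebra of type $B_r$ with parameters $q^{|f|}$ and $q$.
The constituents of $\fF^r\theta$ are labelled, through bipartitions, by the symbols of defect
$f$. The seminormal form \cite[\S10.1]{GP} gives (a), except that $X$ acts on $\chi_{\La_x}$
as $\lambda_\theta x$, for a scalar $\lambda_\theta$ depending only on $\theta$.

Put $p_x=\chi_{\La_x}(1)/(\fF\chi_\La)(1)$, so that $\sum p_x=1$. By (F1), $p_x$ is
proportional, as $x$ varies, to
$$\frac1{q^{2m+2}x^2-1}\prod_{x'\ne x}\frac{qx-x'}{x-x'},$$
where $x'$ runs over the values of the beads with $a\ge-m$, for $m\gg0$. The function
$(q^{2m+2}u^2-1)^{-1}\prod_{x'}(qu-x')/(u-x')$ is a scalar multiple of $\rho_\La(u)$. Hence
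$xp_x$ is proportional to the residue of $\rho_\La$ at $x$. Evaluating at $u=0$ determines the
constant, and we obtain
\begin{equation}\label{series}
\sum_{x\in A(\La)}\frac{xp_x}{u-x}=q^{c-2}\rho_\La(u).
\end{equation}

On the other hand, $X^i$ is right multiplication by an element of $\ep\sO G_{n+1}\ep$
commuting with $G_n$. Its component supported on $P$ is $\ep z_i$, with $z_i\in Z(\sO G_n)$.
Computing the trace of $X^i$ on $\fF\chi_\La$, we find that $z_i$ acts on $\chi_\La$ as
$\lambda_\theta^i\sum p_xx^i$. Since $tUt^{-1}\cap P=1$, we have
$z_2=q^{2(n+c-1)}/|U|=q^{c-2}$. By \eqref{series}, also $\sum p_xx^2=q^{c-2}$. Therefore
$\lambda_\theta=\pm1$.

Transposing all labels in the series of $\theta$ changes the sign of $\lambda_\theta$, so we
may arrange that $\lambda_\theta=1$. In type $D$, twisting by $\sgn$ changes the sign of $X$,
so this choice is compatible with $\chi_{\La^t}=\chi_\La\otimes\sgn$. This proves (a). Now the
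coefficients of \eqref{series}, expanded in powers of $u^{-1}$, are the scalars by which the
$z_i$ act on $\chi_\La$. Their reductions are constant on blocks, and (b) follows.
\end{proof}

\begin{thm}\label{hc}
For every core $\ka$, every $w\ge0$ and every $\ga\in I$, the blocks $B(\ka,w)$ and
$B(s_\ga\ka,w)$ are derived equivalent.
\end{thm}

\begin{proof}
Transposition conjugates $s_\ga$ to $s_{-\ga}$. So we may assume that $\ka$ is the core of a
label $\La$ of weight $w$, chosen as in Lemma \ref{eig}. Let $\mathcal A$ be the sum of the
module categories of the unipotent blocks of the $kG_n$. Let $\fF_\ga$ and $\fE_\ga$ be the
generalized $\ga$-eigenspaces of $X$ on $\fF$ and $\fE$. They are biadjoint, and $T$ preserves
$\fF_\ga^2$.

On the span of the labels, $\fF_\ga$ raises a bead from runner $\ga$, and $\fE_\ga$ is its
transpose. Since $q\ne1$ in $k$, the pairs of positions involved are disjoint. We thus get a
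direct sum of tensor powers of the two-dimensional $\mathfrak{sl}_2$-module. In it,
$[\fE_\ga,\fF_\ga]$ acts on $\La$ as $h_\ga(\La)$, and the simple reflection sends $\La$ to
$\pm s_\ga\La$. By Lemmas \ref{span} and \ref{eig}(b), $\BQ\otimes K_0(\mathcal A)$ is a locally
finite $\mathfrak{sl}_2$-module in which the classes of simple modules are weight vectors.

So we have an $\mathfrak{sl}_2$-categorification in the sense of \cite{CR}. By
\cite[Thm.~6.4]{CR}, there is a self-equivalence of $D^b(\mathcal A)$ inducing the simple
reflection on $K_0$. It permutes the blocks, and sends $\dec\chi_\La$ to
$\pm\dec\chi_{s_\ga\La}$.
\end{proof}

\section{A tilting complex}

In this section and the next, $\bG$ is any connected reductive group over
$\overline{\mathbb F}_q$ with Frobenius map $F$, and $G=\bG^F$. We write $\Hom^i(-,-)$ for
$\Hom(-,-[i])$. For a parabolic subgroup $\bP=\bL\bU$ with $F$-stable Levi complement $\bL$,
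put $L=\bL^F$ and
\begin{gather*}
Y_\bP=\{g\bU\mid g^{-1}F(g)\in\bU F(\bU)\},\\
\sR_\bP=R\Gamma_c(Y_\bP,k)[\dim Y_\bP]\otimes^{\mathbb L}_{kL}-.
\end{gather*}
The complex $R\Gamma_c(Y_\bP,k)$ is perfect on each side, and it is the reduction of a complex
over $\sO$ with the same property. Let $\sX_G$ be the set of complexes $\sR_\bB(k\bT^F)$, where
$\bT$ is an $F$-stable maximal torus and $\bB\supseteq\bT$ is a Borel subgroup. By
\cite[Th.~A]{BR}, $\sX_G$ generates the perfect complexes of $kG$-modules as a thick subcategory.

\begin{defn}
Let $\sP_G$ be the class of complexes $Q$ which are obtained from $\sX_G$ by taking extensions
and direct summands (but no shifts), and which satisfy $\Hom^i(Q,X)=0$ for all $i>0$ and
$X\in\sX_G$.
\end{defn}

For perfect complexes, $\Hom^i(Q,Q')$ is dual to $\Hom^{-i}(Q',Q)$, because $kG$ is a symmetric
algebra. Hence $\Hom^i(Q,Q')=0$ for $Q,Q'\in\sP_G$ and $i\ne0$. The K\"unneth formula gives
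$\sP_G\boxtimes\sP_{G'}\subseteq\sP_{G\times G'}$. We now show that $\sP_G$ has enough objects.

Fix $\bT\subseteq\bB$ as above, with $\bB$ not necessarily $F$-stable. Let
$\bH\subseteq\bB\times F(\bB)$ be the group of pairs $(b,b')$ whose components $t,t'$ in $\bT$
satisfy $t'=F(t)$. It acts on $\bG$ by $g\mapsto bgb'^{-1}$. We work in the bounded constructible
equivariant derived category $D_\bH(\bG)$ with coefficients in $k$, which is the category studied
in \cite{E1}. Write $\pD$ for the non-positive part of its perverse $t$-structure.

By Lang's theorem, the orbits are the double cosets $\bB nF(\bB)$, for $n\in N_\bG(\bT)$. They are
affine varieties. Number them $O_1,\dots,O_N$ by increasing dimension, with inclusions $j_i$. A
stabilizer in $O_i$ has unipotent identity component and component group $A_i\cong\bT^{nF}$, so
$D_\bH(O_i)\simeq D^b(kA_i)$. Put
$$\De_i=j_{i!}(kA_i)[\dim O_i],\qquad\nabla_i=j_{i*}(kA_i)[\dim O_i].$$
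Both lie in $\pD$, the second by Artin's theorem \cite[4.1.1]{BBD}.

Let $\mathcal L(g)=g^{-1}F(g)$. For $A\in D_\bH(\bG)$, the complex $\mathcal L^*A[-\dim\bB]$
descends to a $G$-equivariant complex $\bar A$ on $\bG/\bB$. Define
$$\ch(A)=R\Gamma(\bG/\bB,\bar A)\in D^b(kG).$$
If $O_i=\bB nF(\bB)$ and $\mathcal L(x)=n$, then $\ch(\De_i)$ is the member of $\sX_G$ defined by
$x\bT x^{-1}\subseteq x\bB x^{-1}$. Every member of $\sX_G$ arises in this way.

The objects in the next lemma are projective perverse sheaves, whose existence is shown in
\cite{E1}. We give a direct proof of the properties we need.

\begin{lem}\label{proj}
There are objects $P_1,\dots,P_N$ of $D_\bH(\bG)$ such that

$(a)$ $\Hom^m(P_i,A)=0$ for all $m>0$ and $A\in\pD$;

$(b)$ each $P_i$ is an iterated extension of direct summands of sums of the $\De_j$;

$(c)$ the $P_i$ generate the same triangulated subcategory as the $\De_i$.
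\end{lem}

\begin{proof}
The graded space $\Hom^\bullet(\De_i,\De_j)$ is finite dimensional. It vanishes for $i>j$, and is
concentrated in degree $0$ for $i=j$. Start with $Z=\De_i$, and take $j=i+1,\dots,N$ in turn. If
$m>0$ is maximal with $\Hom^m(Z,\De_j)\ne0$, replace $Z$ by the fibre of the map
$Z\to\De_j[m]^{\oplus a}$ given by a basis of this space. The new object has no maps to $\De_j[m']$
for $m'\ge m$, and its maps to the shifts of $\De_{j'}$, $j'<j$, are unchanged. After finitely many
steps we reach an object $P_i$ with $\Hom^m(P_i,\De_j)=0$ for all $m>0$ and all $j$. It is an
iterated extension of $\De_i$ and of objects $\De_j[m]$ with $j>i$, $m\ge0$. This gives (c).

For a $kA_j$-module $M$, put $H^m(M)=\Hom^m(P_i,j_{j!}M[\dim O_j])$. These groups vanish for $m$
above a bound independent of $M$, since $P_i$ is built from the $\De$'s and each functor
$j_{i'}^!j_{j!}$ has finite cohomological amplitude. They also vanish for $m>0$ when $M$ is free.
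Writing $M$ as a quotient of a free module, we obtain $H^m(M)=0$ for all $m>0$ by descending
induction on $m$. Every object of $\pD$ is an iterated extension of objects $j_{j!}M[\dim O_j+m]$
with $m\ge0$, so (a) follows.

By construction, $j_j^*P_i[-\dim O_j]$ is a perfect complex of $kA_j$-modules with cohomology in
degrees $\le0$. Applying (a) to $\nabla_j$ shows that it has no cohomology in negative degrees. As
$kA_j$ is self-injective, it is a projective module. This proves (b).
\end{proof}

The filtration used in the next proof is familiar from the theory of character sheaves \cite{MV}.

\begin{lem}\label{van}
If $P\in D_\bH(\bG)$ has property $(a)$ of Lemma \ref{proj}, then $\Hom^m(\ch P,\ch A)=0$ for all
$m>0$ and $A\in\pD$.
\end{lem}

\begin{proof}
By base change and adjunction, $\Hom^\bullet(\ch P,\ch A)$ is the $G$-equivariant
$\Hom^\bullet(pr_1^*\bar P,pr_2^!\bar A)$ on $\bG/\bB\times\bG/\bB$. Filter it by the $\bG$-orbits.
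The orbit of $(\bB,n\bB)$ is $\bG/\bB_n$, where $\bB_n=\bB\cap n\bB n^{-1}$. Both projections from it
are smooth of relative dimension $l=\dim\bB/\bB_n$. Using the Lang map, we identify its contribution
with
$$\Hom^\bullet_{\bB_n}(P,A_n[2l]).$$
Here $\bB_n$ acts on $\bG$ through $b\mapsto(b,F(b))$, and $A_n$ is the pull-back of $A$ under
$g\mapsto n^{-1}gF(n)$.

Both $P$ and $A_n$ are equivariant for the larger group $\bH_n=\bH\cap(\bB_n\times F(\bB_n))$. Since
$\bH_n/\bB_n$ is an affine space, the forgetful functor $D_{\bH_n}(\bG)\to D_{\bB_n}(\bG)$ is fully
faithful. So the contribution equals $\Hom^\bullet_\bH(P,a_*\tilde A_n[2l])$, where
$a:\bH\times^{\bH_n}\bG\to\bG$ is the action map and $\tilde A_n$ is the complex induced by $A_n$. Now
$\bH/\bH_n$ is an affine space of dimension $2l$. Hence $\tilde A_n[2l]$ lies in non-positive perverse
degrees, and $a$ is affine. By Artin's theorem, $a_*\tilde A_n[2l]\in\pD$. Each contribution therefore
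vanishes in positive degrees.
\end{proof}

\begin{thm}\label{tilt}
The complex $\sT_G=\bigoplus_i\ch(P_i)$ is a tilting complex for $kG$. For a perfect complex $Q$, the
following are equivalent:

$(1)$ $Q\in\sP_G$;

$(2)$ $\Hom^i(\sT_G,Q)=0$ for all $i\ne0$;

$(3)$ $Q$ is a direct summand of a sum of copies of $\sT_G$.

\noindent Moreover, the Gelfand--Graev modules of $kG$ belong to $\sP_G$.
\end{thm}

\begin{proof}
Lemmas \ref{proj}(b) and \ref{van} show that $\sT_G\in\sP_G$. It generates the perfect complexes by
Lemma \ref{proj}(c), so it is a tilting complex. The implications $(3)\Rightarrow(1)\Rightarrow(2)$ are
now clear. Assume (2). By duality, also $\Hom^i(Q,\sT_G)=0$ for $i\ne0$. Under the derived equivalence
defined by $\sT_G$ \cite{R1}, $Q$ corresponds to a module of finite projective dimension having no
higher extensions with the regular module. Such a module is projective, which gives (3).

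Let $\Gamma$ be a Gelfand--Graev module. By a theorem of Dudas \cite{D}, $\Hom^i(\Gamma,X)=0$ for
$X\in\sX_G$ and $i\ne0$. The same then holds for $X=\sT_G$, and (2) follows by duality.
\end{proof}

For $SL_2(q)$, the Steinberg character occurs in a lift of $\sT_G$ in degree $0$ and the trivial
character in degree $1$. One may think of the $t$-structure defined by $\sT_G$ as a categorical form of
Ennola duality. Compare the discussion of unitary groups in \cite{Ro}, and see \cite{E3} for the
disjointness conjectures on varieties attached to roots of the full twist, such as the longest element
of the Weyl group.

\section{Induction along opposite parabolic subgroups}

{\it Throughout this section, $\bP=\bL\bU$ is a parabolic subgroup with $F$-stable Levi complement $\bL$,
and $F(\bP)$ is opposite to $\bP$.}

\begin{thm}\label{opp}
We have $\sR_\bP(\sP_L)\subseteq\sP_G$.
\end{thm}

\begin{proof}
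Choose an $F$-stable maximal torus and a Borel subgroup $\bB_L$ of $\bL$ containing it. Apply Section 3
to $\bB_L\subseteq\bL$ and to $\bB=\bB_L\bU\subseteq\bG$. Then $\bH=\bH_L\ltimes(\bU\times F(\bU))$. By
our hypothesis, $\bG_0=\bU\bL F(\bU)\cong\bU\times\bL\times F(\bU)$ is {\it open} in $\bG$. Let $j$ be
its inclusion. Pull-back to $\bG_0$, shifted by $2\dim\bU$, gives an equivalence
$D_{\bH_L}(\bL)\simeq D_\bH(\bG_0)$, $A\mapsto A_0$. It is exact for the perverse $t$-structures and
matches the objects $\De_i$.

Let $P$ be one of the objects of Lemma \ref{proj} for $\bL$. Then $j_!P_0$ has property (b) of that
lemma. It has property (a) as well, because $j_!$ is left adjoint to the $t$-exact functor $j^*$. By
Lemma \ref{van}, $\ch(j_!P_0)\in\sP_G$.

By Lang's theorem for $\bL$, the map $(g\bU,l\bB_L)\mapsto gl\bB$ identifies $Y_\bP\times^L\bL/\bB_L$
with $\{g\bB\mid\mathcal L(g)\in\bG_0\}$. The complex $\overline{j_!P_0}$ is extended by zero from this
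open set, and its pull-back to $Y_\bP\times\bL/\bB_L$ is $k[\dim Y_\bP]\boxtimes\bar P$. As $L$ acts
freely on $Y_\bP$, we get $\ch(j_!P_0)\cong\sR_\bP(\ch P)$. Thus $\sR_\bP(\sT_L)\in\sP_G$, and the result
follows from Theorem \ref{tilt}.
\end{proof}

\begin{cor}\label{sign}
There are signs $\eta_\chi=\pm1$, defined for the irreducible characters of all finite reductive groups,
with $\eta_{\chi\otimes\chi'}=\eta_\chi\eta_{\chi'}$ for direct products, such that
$$(-1)^{\dim Y_\bP}\,\eta_\psi\,\eta_\chi\,\langle R_L^G\psi,\chi\rangle\ge0$$
for all $\bP$ as above, all $\psi\in\Irr(L)$ and all $\chi\in\Irr(G)$.
\end{cor}

\begin{proof}
By \cite{R2}, $\sT_G$ lifts to a tilting complex $\tilde\sT_G$ for $\sO G$. Every $\chi$ occurs in the
cohomology of $K\otimes\tilde\sT_G$, say in degree $n_\chi$. Let $\tilde Q$ be a perfect complex over
$\sO G$ whose reduction lies in $\sP_G$. By Nakayama's lemma, $\Hom^\bullet(\tilde\sT_G,\tilde Q)$ is
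concentrated in degree $0$. Hence $\chi$ can occur in the cohomology of $K\otimes\tilde Q$ only in degree
$n_\chi$. Put $\eta_\chi=(-1)^{n_\chi}$, and apply this observation to
$\tilde Q=\sR_\bP(\tilde\sT_L)$. Since $\psi[-n_\psi]$ is a summand of $K\otimes\tilde\sT_L$, the
character $\chi$ can occur in $\sR_\bP(\psi)$ only in degree $n_\chi-n_\psi$.
\end{proof}

We shall apply Theorem \ref{opp} through the following criterion.

\begin{lem}\label{crit}
Let $b$ and $b'$ be block idempotents of finite reductive groups $G$ and $G'$. Let
$M:D^b(kGb)\to D^b(kG'b')$ be given by a complex of bimodules which is perfect on each side, and let $M^*$
be given by the dual complex. Assume that $M(b\sP_G)\subseteq\sP_{G'}$, and that $M$ and $M^*$ induce
mutually inverse maps of Grothendieck groups. Then $M$ is an equivalence.
\end{lem}

\begin{proof}
Blocks are symmetric algebras, so $M^*$ is both left and right adjoint to $M$. Criterion (2) of Theorem
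\ref{tilt} then gives $M^*(b'\sP_{G'})\subseteq\sP_G$. The tilting complex $b\sT_G$ defines a bounded
$t$-structure on $D^b(kGb)$ whose heart is the module category of a finite dimensional algebra, and
likewise for $b'$. By adjunction, $M$ and $M^*$ are $t$-exact for these $t$-structures.

Let $S$ be a simple object of the first heart. Then $M^*MS$ lies in the heart and has the same class as
$S$, so it is isomorphic to $S$. In particular $MS\ne0$. Hence the unit $S\to M^*MS$ is non-zero, and is an
isomorphism. The simple objects generate $D^b(kGb)$, so the unit is an isomorphism of functors. The same
argument applies to the counit.
\end{proof}

\section{The derived equivalence classes}

We return to the classical groups of Section 1.

\begin{thm}\label{scopes}
Let $e\ge2$, and let $\ka$ be a $w$-admissible core. Then $B(\ka,w)$ and $B(\sigma\ka,w)$ are derived
equivalent.
\end{thm}

\begin{proof}
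Let $G$ and $G'$ be the groups to which these blocks belong. Their ranks are $n$ and $n+r$, where $r$ is the
number of beads transferred by $\sigma$. Let $\La$ run over the symbols of core $\ka$ and weight $w$.

We first pass to the connected groups. In type $D$ we have $D(\La)\ne0$, so $\chi_\La$ and
$\chi_\La\otimes\sgn$ lie in different blocks by Lemma \ref{eig}(b). The block of $G^\circ$ below them is thus
$G$-stable and covered by two blocks, and each of these is isomorphic to it. By Lemma \ref{moves}(a), the same
is true for $\sigma\La$. So in all types we may replace $G$, $G'$ by $G^\circ$, $G'^\circ$. Let $b$, $b'$ be the
block idempotents. By (F2), their unipotent characters are the $\chi_\La$ and the $\chi_{\sigma\La}$,
respectively.

The group $G'$ has a Levi subgroup $L=G\times GU_r(q)$. (In type $D$, the signs of $G$ and $G'$ differ by
$(-1)^r$, as $\sigma$ changes the defect by $2r$ modulo $4$.) Over $\overline{\mathbb F}_q$, the centre of the
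unitary factor has two isotropic eigenspaces of dimension $r$, which $F$ exchanges. Let $\bP$ be the stabilizer
of one of them, so that $F(\bP)$ is opposite to $\bP$. Let $\Gamma$ be the Gelfand--Graev module of $GU_r(q)$,
and define
$$M:D^b(kGb)\to D^b(kG'b'),\qquad M(Z)=b'\,\sR_\bP(Z\boxtimes\Gamma).$$
This functor is given by a complex of bimodules which is perfect on each side and is defined over $\sO$. By
Theorems \ref{tilt} and \ref{opp}, $M(b\sP_G)\subseteq\sP_{G'}$. It remains to check the last hypothesis of
Lemma \ref{crit}.

For $\pi\in\mathfrak S_r$, let $T_\pi$ be the corresponding maximal torus of $GU_r(q)$. It is a product of cyclic
tori of orders $q^m-(-1)^m$, one for each cycle of $\pi$, where $m$ is the length of the cycle. The character of
the projective lift of $\Gamma$ is \cite[\S10]{DL}
\begin{equation}\label{gg}
\frac1{r!}\sum_{\pi\in\mathfrak S_r}\epsilon_\pi\sum_{\theta\in\Irr(T_\pi)}R_{T_\pi}^{GU_r(q)}(\theta),
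\qquad\epsilon_\pi=\pm1.
\end{equation}
Put $R_\pi(\chi)=R_{G\times T_\pi}^{G'}(\chi\otimes1)$. By transitivity and (F4), $R_\pi(\chi_\La)$ is a signed
sum over sequences of moves whose lengths are the cycle lengths of $\pi$. Lemma \ref{moves}(a) ensures that no
degenerate symbol occurs. By Lemma \ref{moves}(b),
\begin{equation}\label{R}
b'R_\pi(\chi_\La)=0\quad(\pi\ne1),\qquad b'R_1(\chi_\La)=r!\,c_\La\,\chi_{\sigma\La},
\end{equation}
where $r!\,c_\La$ is a sum of $r!$ signs, one for each order of making the moves. Each move of length one comes
from induction along a parabolic subgroup opposite to its Frobenius image. By Corollary \ref{sign}, the product
of the signs along a sequence depends only on its end points. Therefore $c_\La=\pm1$.

Now consider $R_{G\times T_\pi}^{G'}(\chi_\La\otimes\theta)$. By \cite{BM}, it has no constituent in a unipotent
block unless $\theta$ has $\ell$-power order. In that case, it has the same reduction modulo $\ell$ as
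$R_\pi(\chi_\La)$. Since $e\ge2$, the order $(q+1)^r$ of $T_1$ is prime to $\ell$. So \eqref{gg} and \eqref{R}
give
$$M(\dec\chi_\La)=\epsilon\,c_\La\dec\chi_{\sigma\La},\qquad\epsilon=(-1)^{\dim Y_\bP}\epsilon_1.$$
On ordinary characters, $M^*$ is adjoint to $M$. Lusztig restriction preserves unipotent characters, so only the
unipotent characters of $b$, and only the terms of \eqref{gg} with $\theta=1$, contribute to
$M^*(\chi_{\sigma\La})$. By \eqref{R} again, $M^*(\chi_{\sigma\La})=\epsilon\,c_\La\chi_\La$. In view of (F3), $M$
and $M^*$ induce mutually inverse maps of Grothendieck groups.
\end{proof}

Let $G[w]$ be $SO_{2ew+1}(q)$, $Sp_{2ew}(q)$ or $O^\tau_{2ew}(q)$, according to the type. Here $\tau=(-1)^w$ if
$\ell$ is unitary, and $\tau=+$ if $\ell$ is linear. The symbol of the trivial character of $G[w]$ has a core of
rank $0$, and hence has weight $w$.

\begin{thm}\label{mainthm}
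Let $\ell$ be an odd prime not dividing $q(q-1)$, and fix the type $B$, $C$ or $D$. Every unipotent block of
weight $w$ is derived equivalent to the principal block of $kG[w]$. Unipotent blocks of different weights are not
derived equivalent.
\end{thm}

\begin{proof}
By Theorems \ref{hc} and \ref{scopes}, the derived equivalence class of $B(\ka,w)$ is constant under the relations
of Lemma \ref{conn}. It is therefore independent of $\ka$, which proves the first assertion. The order of a defect
group is the largest elementary divisor of the Cartan matrix, so it is a derived invariant. For the principal block
of $G[w]$, it is the $\ell$-part of $|G[w]|$, which increases strictly with $w$.
\end{proof}

It follows that the centre and the Hochschild cohomology ring of a unipotent block, and its Cartan matrix up to
integral congruence, depend only on $q$, $\ell$, the type and the weight. We also obtain a result for the connected
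groups of type $D$, which are those considered in \cite{DS2}.

\begin{cor}\label{so}
Let $G=O^\pm_{2n}(q)$. Every unipotent block of $kG^\circ$ of weight $w$ whose core is not degenerate is derived
equivalent to the principal block of $kO^\tau_{2ew}(q)$.
\end{cor}

\begin{proof}
The number $N_w$ of symbols with a given core and weight $w$ does not depend on the core. By (F3), a block $b$ as in
the statement has $N_w$ simple modules, and all of them are $G$-stable. So $kGb$ has $2N_w$ simple modules.

Choose a core $\ka$ with $D(\ka)\ne0$. As at the start of the proof of Theorem \ref{scopes}, $B(\ka,w)$ is isomorphic
to a block of a connected group, and has $N_w$ simple modules. By Theorem \ref{mainthm}, every unipotent block of
weight $w$ in type $D$ has $N_w$ simple modules. Hence $kGb$ is a sum of two blocks. Each is isomorphic to
$kG^\circ b$, and Theorem \ref{mainthm} applies.
\end{proof}

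\section{The remaining cases}

\begin{rems}
(a) The equivalences of Theorem \ref{scopes} cannot in general be replaced by Morita equivalences, however far apart
the runners are. Let $\ell$ be unitary and $w=1$. The Brauer tree is then a line, with $\nu$ edges on one side of the
exceptional vertex and $2e-\nu$ on the other \cite{FS2}, where $\nu$ is the invariant in the proof of Lemma \ref{conn}.
The equivalences of Section 2 preserve this shape, while $\sigma$ changes $\nu$ by $2$.

(b) Two cases are not covered. For the blocks of $SO^\pm_{2n}(q)$ with degenerate core, one would need the equivalences
of Section 2 to be compatible with twisting by $\sgn$. For $\ell\mid q-1$, Harish-Chandra induction does not change the
core, so we have no means of reaching an admissible one.

(c) Theorem \ref{mainthm} does not compute the decomposition numbers at unitary primes. It shows that, for questions
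about derived categories, there is just one block to be understood in each type and weight. It seems likely that the
three principal blocks in that theorem are derived equivalent to one another, and to a block of a general linear group
over a suitable field. This would reduce all these blocks to type $A$ at the derived level, including those at unitary
primes. The functors used here do not change the type, and we have no proof of this.
\end{rems}

\end{document}
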